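\documentclass[10pt]{amsart}
\usepackage[top=3cm, bottom=3cm, left=3cm, right=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{\mathbf y}

\begin{document}
\title[The Kaplan--Yorke formula for SPDEs]{The Kaplan--Yorke formula for stochastic evolution equations driven by white or fractional noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Hilbert-valued random dynamical systems driven by a fractional Brownian motion, and their ergodic invariant measures that depend only on the past of the noise. If the two-point motion is nondegenerate and the top Lyapunov exponent is not zero, we prove that the sample measures are exact dimensional, with the dimension conjectured by Kaplan and Yorke. The result applies to parabolic equations with nonlinear multiplicative noise of any size and Hurst parameter in $(1/2,1)$. It also applies to the two-dimensional Navier--Stokes equations with noise on four Fourier modes, for every viscosity and every Hurst parameter, white noise included.
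\end{abstract}
\maketitle

\section{Introduction}

This article is concerned with the long-time behavior of the evolution equation
\begin{equation}\label{P}
du(t)=(Au(t)+F(u(t)))dt+G(u(t))d\omega(t),\qquad u(0)=x\in V,
\end{equation}
where $V$ is a Hilbert space, $A$ is a negative self-adjoint operator and $\omega$ is a fractional Brownian motion with Hurst parameter $H$. We also treat the randomly forced Navier--Stokes equations. Our aim is to compute the dimension of the statistical equilibrium that lives on the random attractor.

For $H>1/2$ the integral in \eqref{P} can be defined path by path. In this way the equation was shown to generate a random dynamical system in \cite{CGGS}, and a multivalued one, when $G$ is only Lipschitz, by Garrido-Atienza, Schmalfu\ss{} and Valero \cite{GSV}. The purpose of such constructions is to describe the asymptotic dynamics. Random attractors for fractional and rough noise have been obtained in \cite{GGS} and \cite{NS}, among others, and synchronization has been studied in \cite{BG}. Much less is known about what the attractor carries when trajectories do not synchronize, even if $H=1/2$.

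There is a classical prediction. Let $\mu$ be an ergodic invariant measure with sample measures $\mu_\omega$ and Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$, repeated according to multiplicity. Let $k\ge0$ be the largest integer with $\lambda_1+\dots+\lambda_k\ge0$. The conjecture of Kaplan and Yorke, see \cite{FKYY}, says that the physically relevant measure of a typical system has dimension
\begin{equation}\label{KY}
d_L=k+\frac{\lambda_1+\dots+\lambda_k}{|\lambda_{k+1}|}.
\end{equation}
That $d_L$ is an upper bound goes back to Ledrappier \cite{L}. Equality was proved by Ledrappier and Young \cite{LYdim} for compositions of independent, sufficiently random diffeomorphisms of a compact manifold. In infinite dimensions there are upper bounds of this type for measures and for attractors, see \cite{CF85}, \cite{T}, \cite{CrF98} and \cite{D}. There is also a theory of entropy and SRB measures \cite{BY}, and recently the projective process of the Navier--Stokes equations with nondegenerate noise has been analyzed in \cite{LLL}. We are not aware of a proof of equality for a stochastic partial differential equation, nor for fractional noise in any dimension.

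Our main result, Theorem \ref{main}, states that
\begin{equation}\label{exact}
\lim_{r\to0}\frac{\log\mu_\omega(B(x,r))}{\log r}=d_L\qquad\text{for $\mu$-almost every }(x,\omega),
\end{equation}
provided that $\mu_\omega$ depends only on the past of the noise, that $\lambda_1\ne0$, and that the derivative of the two-point motion with respect to the noise has dense range. The last condition is purely qualitative, and exponents other than $\lambda_1$ may vanish. We verify it for a class of equations \eqref{P} in Theorem \ref{thP}. In Theorem \ref{thNS} we show that it holds for the Navier--Stokes equations on the two-dimensional torus, with any viscosity, any smooth deterministic force and an arbitrarily small noise on four modes, for all $H\in(0,1)$. We do not determine the sign of $\lambda_1$. For the Navier--Stokes equations it is expected to be positive at small viscosity, and this has been proved for Galerkin truncations \cite{BP}. If $\lambda_1=0$ we obtain only the upper bound. The coefficients of \eqref{P} will be smooth, so that Lyapunov exponents are defined.

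The proof in \cite{LYdim} uses transition densities and conditional measures on invariant foliations. We argue instead with two points chosen independently from $\mu_\omega$. If they are very close, we go back to the last time at which they were well separated and vary finitely many components of the noise at that time only. The memory of the noise then plays no role. The decomposition by the time of separation is modeled on the work of Jordan, Pollicott and Simon \cite{JPS} on random self-affine sets. In infinite dimensions one cannot expect to move one point while keeping the other fixed. We overcome this by covering the possible trajectories of the first point with about $p^{-1}$ tubes, each of which contains both points with probability at most about $p^2$. Return times are coded in the spirit of Ma\~n\'e \cite{M}, which allows us to do without quantitative nondegeneracy.

Section \ref{pre} contains the setting and the hypotheses. The upper estimate in \eqref{exact} is proved in Section \ref{up} and the lower estimate in Section \ref{low}. Section \ref{secP} deals with equation \eqref{P}, for which we have to prove backward uniqueness, and Section \ref{secNS} with the Navier--Stokes equations.

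\section{Preliminaries}\label{pre}

Let $V$ and $U$ be separable Hilbert spaces, possibly of finite dimension. Balls $B(x,r)$ are closed, and $c$, $C$ denote constants that may vary. The noise is the two-sided fractional Brownian motion $\sum_i\sqrt{q_i}\,\beta_i^Hf_i$. Here $H\in(0,1)$, $(f_i)$ is an orthonormal basis of $U$, the $q_i>0$ are summable, and the scalar processes $\beta_i^H$ are independent.

Fix $\gamma\in(H/2,H)$, with $\gamma>1/2$ if $H>1/2$. We use the model $(\Omega,\PP,\theta)$ of \cite[Section 4]{GSV}: $\Omega$ is the Polish space of paths $\R\to U$ that vanish at zero and are locally $\gamma$-H\"older limits of smooth paths, and $\theta_t\omega=\omega(t+\cdot)-\omega(t)$. The map $\theta_1$ is ergodic, since the increments are Gaussian with correlations tending to zero. The restrictions of these paths to $[0,1]$ form a separable Banach space $W$ with the $\gamma$-H\"older norm, and we put
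\[
\omega_j=(\theta_j\omega)|_{[0,1]}\in W,\qquad j\in\Z.
\]
Let $\mathcal D$ be the span of the paths $f_i\int_0^\cdot\phi$ with $\phi\in C_c^\infty(0,1)$. It is dense in $W$, because $W^{1,p}$ embeds in $C^\gamma$ for large $p$.

We describe the system by its time-one map $\Phi$, and we always assume:
\begin{itemize}
\item[(H1)] $\Phi\in C^2(V\times W,V)$, each map $\Phi(\cdot,w)$ is injective, and each operator $D_x\Phi(x,w)$ is injective and compact.
\end{itemize}
On $Z=V\times\Omega$ define $\Theta(x,\omega)=(\Phi(x,\omega_0),\theta_1\omega)$. For $z=(x,\omega)$ we write $x_n$ for the first component of $\Theta^nz$, and $J^n(z)$, $n\ge 0$, for its derivative with respect to $x$. The trajectory of another point $y$ under the same noise is denoted by $y_n$.

\begin{definition}
A Markov measure is a $\Theta$-invariant probability measure $\mu=\mu_\omega(dx)\PP(d\omega)$ on $Z$ such that $\mu_\omega$ is a measurable function of $(\omega_j)_{j<0}$.
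\end{definition}

This is the usual name \cite{A}, although no Markov property is involved. Since $\Theta$ is a continuous injection, it is invertible on an invariant Borel set of full measure, so $x_n$ is defined for all $n\in\Z$. The measure
\[
\hat\mu=\mu_\omega(dx)\mu_\omega(dy)\PP(d\omega)
\]
is invariant under the two-point motion $(x,y,\omega)\mapsto(x_1,y_1,\theta_1\omega)$. Until the end of Section \ref{low} we fix an ergodic Markov measure $\mu$. Put
\[
M(z)=1+\sup_{\|y-x\|\le1}\big(\|D_x\Phi(y,\omega_0)\|+\|D^2_x\Phi(y,\omega_0)\|\big).
\]
We assume the first of the following hypotheses from now on, and the second in Section \ref{low}.
\begin{itemize}
\item[(H2)] $\log M\in L^1(\mu)$, and $\mu_\omega$ has compact support almost surely.
\item[(H3)] There is a Borel set $W_*\subset W$ with $\PP(\omega_0\in W_*)=1$ such that, for all $w\in W_*$ and all $x\neq y$, the operator $h\mapsto(D_w\Phi(x,w)h,D_w\Phi(y,w)h)$ has dense range in $V\times V$.
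\end{itemize}

The Gaussian law of the noise and the measurability with respect to the past enter the proof of \eqref{exact} only through the next lemma.

\begin{lemma}\label{split}
Let $h:\R^m\to\mathcal D$ be linear and injective. There are a nondegenerate Gaussian vector $g\in\R^m$ and a random path $\omega^\perp$ such that
\[
\omega_{-1}=\omega^\perp_{-1}+hg,\qquad\omega_j=\omega_j^\perp\quad\text{for }j\ne-1,
\]
and $g$ is independent of $(x_{-1},y_{-1},\omega^\perp)$ under $\hat\mu$.
\end{lemma}

\begin{proof}
For a scalar fractional Brownian motion, the squared Cameron--Martin norm of $\int_0^\cdot\phi$ is a multiple of $\int|\hat\phi(\xi)|^2|\xi|^{2H-1}d\xi$, which is finite for $\phi\in C_c^\infty(\R)$. Hence the paths $\omega'$ with $\omega'_{-1}\in h(\R^m)$ and $\omega'_j=0$ for $j\ne-1$ form an $m$-dimensional subspace of the Cameron--Martin space. Let $g$ be the coordinates of the Gaussian projection of $\omega$ on this subspace, and let $\omega^\perp$ be the remainder. These are independent. Given $\omega$, the pair $(x_{-1},y_{-1})$ has law $\mu_{\theta_{-1}\omega}\otimes\mu_{\theta_{-1}\omega}$, which is a function of $(\omega_j^\perp)_{j<-1}$.
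\end{proof}

Let $s_1\ge s_2\ge\cdots$ denote singular values, with $s_i=0$ for $i>\dim V$. By the multiplicative ergodic theorem \cite{R}, \cite{LL}, the limits
\[
\lambda_i=\lim_{n\to\infty}\tfrac1n\log s_i(J^n(z))\in[-\infty,\infty)
\]
exist and are constant almost everywhere, and $\lambda_i\to-\infty$. We define $d_L$ by \eqref{KY}, the fraction being zero if $\lambda_{k+1}=-\infty$. It is convenient to write
\begin{equation}\label{var}
d_L=\inf_{\chi>0}\frac{P(\chi)}{\chi},\qquad P(\chi)=\sum_i(\lambda_i+\chi)^+.
\end{equation}
Indeed, if $\lambda_{k+1}$ is finite, then $P(\chi)\ge\sum_{i\le k}(\lambda_i+\chi)+(d_L-k)(\lambda_{k+1}+\chi)=d_L\chi$, with equality at $\chi=-\lambda_{k+1}$. Otherwise $P(\chi)\ge k\chi$ and $P(\chi)/\chi\to k$ as $\chi\to\infty$.

We call $\chi\in\R$ \emph{admissible} if $\chi>-\lambda_1$ and $-\chi$ is not a Lyapunov exponent. The following is the standard construction of Lyapunov norms from the Oseledets splitting of \cite{LL}; see \cite[Section 4.3]{A} and \cite{LiY}.

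\begin{lemma}\label{norms}
Let $\chi$ be admissible and let $k=k(\chi)$ be the number of $\lambda_i>-\chi$. On an invariant set of full measure there is a measurable splitting $V=E^u(z)\oplus E^s(z)$, preserved by $J=J^1$, with $\dim E^u=k$. For every small $\eps>0$ there are Hilbert norms $|\cdot|_z$ making the splitting orthogonal, and a measurable function $K\ge M$, such that
\[
\|v\|\le|v|_z\le K(z)\|v\|,\qquad K(\Theta^{\pm1}z)\le e^\eps K(z).
\]
From $|\cdot|_z$ to $|\cdot|_{\Theta z}$, the operator $J(z)$ has norm at most $e^{\lambda_1+\eps}$, and
\[
|Jv|\ge e^{-\chi+\eps}|v|\ \text{ on }E^u,\qquad|Jv|\le e^{-\chi-\eps}|v|\ \text{ on }E^s,\qquad|\det J|_{E^u}|\ge e^{\lambda_1+\dots+\lambda_k-k\eps}.
\]
\end{lemma}

Up to a constant factor, $|v|_z^2$ equals $\sum_{n\in\Z}e^{-2n\lambda-2\eps|n|}\|J^nv\|^2$ on the Oseledets space of an exponent $\lambda>-\chi$, where the cocycle is invertible, and $\sum_{n\ge0}e^{2n(\chi+\eps)}\|J^nv\|^2$ on $E^s$.

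\section{Upper estimate of the dimension}\label{up}

The covering argument of this section is of the same kind as those in \cite{L} and \cite{T}. We need a version that is uniform in the past of the noise.

Given $\omega$, a closed set $Y\subset V$ is a \emph{$(\chi,\delta,n)$-tube} if $\|y_j-y'_j\|\le\delta e^{-\chi j}$ for all $y,y'\in Y$ and $0\le j\le n$. For $\Gamma\subset Z$, let $\Gamma[\omega]$ be the set of $(x,\omega')\in\Gamma$ with $\omega'_j=\omega_j$ for all $j\ge0$.

\begin{lemma}[Covering]\label{cover}
Let $\chi,\eps>0$. There are compact sets $\Gamma\subset Z$, of measure arbitrarily close to one, with the following property. For every $\delta>0$ there is $C_\delta$ such that, for all $\omega$ and $n$, the projection of $\Gamma[\omega]$ to $V$ is covered by at most $C_\delta e^{n(P(\chi)+\eps)}$ $(\chi,\delta,n)$-tubes.
\end{lemma}

\begin{proof}
Choose $\chi'=\chi+3\eps'>\chi$ with $P(\chi')<P(\chi)+\eps/2$, and $k$ with $\lambda_{k+1}<-\chi'$. For a block length $m$ write $s_i=s_i(J^m(z))$ and
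\[
a(z)=\big\lceil\log^+(e^{\chi'm}s_{k+1})\big\rceil,\qquad b(z)=\Big\lceil\sum_{i\le k}\log^+(e^{\chi'm}s_i)\Big\rceil,\qquad M_m(z)=\prod_{j<m}M(\Theta^jz).
\]
Let $Y\ni x$ have diameter at most $\rho$, where
\begin{equation}\label{small}
mM_m(z)^2\rho\le e^{-\chi'm}.
\end{equation}
For $y\in Y$ and $j\le m$, Taylor's formula gives $\|y_j-x_j\|\le M_m\rho$ and $\|y_m-x_m-J^m(y-x)\|\le e^{-\chi'm}\rho$. The ellipsoid $J^mB(0,\rho)$ is covered by $c_ke^{b}$ balls of radius $2e^{a-\chi'm}\rho$. Therefore $Y$ splits into at most $c_ke^{b(z)}$ parts whose images at time $m$ have diameter at most $e^{2+a(z)-\chi'm}\rho$.

As $m\to\infty$ we have $a/m\to0$ and $b/m\to P(\chi')$ almost everywhere. The convergence also holds in $L^1$, because the functions $m^{-1}\log M_m$ are uniformly integrable. The conditional expectations of $a/m$ and $b/m$ on the $\Theta^m$-invariant sets then have the same limits in $L^1$. For large $m$, the ergodic theorem for $\Theta^m$ thus provides a compact set $\Gamma$, of measure as close to one as we wish, and a constant $C$ such that for $z\in\Gamma$ and $l\ge0$
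\[
\sum_{j<l}\big(2+a(\Theta^{jm}z)\big)\le C+lm\eps',\qquad\sum_{j<l}b(\Theta^{jm}z)\le C+lm\Big(P(\chi)+\frac\eps2\Big),\qquad M_m(\Theta^{lm}z)\le Ce^{lm\eps'}.
\]

Let $l=\lceil n/m\rceil$. Split $\Gamma[\omega]$ according to the values of $a(\Theta^{jm}z)$ and $b(\Theta^{jm}z)$, $j<l$. The number of sequences of $2l$ nonnegative integers with sum at most $s$ is at most $e^{s/m}(\sum_{i\ge0}e^{-i/m})^{2l}$. So we obtain at most $C'(cm)^{2l}$ sets, with $c$ independent of $m$. Split them further by a finite cover of the projection of $\Gamma$ by sets of diameter $\rho_0$. Now apply the first paragraph $l$ times, each time with any point of the part under consideration as $z$.

At time $jm$ the diameters are at most $e^C\rho_0e^{-(\chi+2\eps')jm}$. If $\rho_0$ is small, depending on $\delta$, then \eqref{small} holds at every stage and the diameter at each time $i\le n$ is at most $\delta e^{-\chi i}$. The closures of the parts are therefore tubes. There are at most $C_\delta(c_kc^2m^2)^le^{lm(P(\chi)+\eps/2)}$ of them, which gives the claim if $m$ was chosen large enough.
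\end{proof}

\begin{theorem}\label{upper}
Under (H1) and (H2), the upper limit of the quotient in \eqref{exact} is at most $d_L$ almost everywhere.
\end{theorem}

\begin{proof}
Take $\chi,\eps>0$ and a set $\Gamma$ of positive measure from Lemma \ref{cover}. For each $\omega$, the fiber of $\Theta^n\Gamma$ over $\omega$ is covered by $Ce^{n(P(\chi)+\eps)}$ closed sets of diameter at most $e^{-\chi n}$. Hence
\[
\mu\big\{z\in\Theta^n\Gamma:\mu_\omega(B(x,e^{-\chi n}))<e^{-n(P(\chi)+2\eps)}\big\}\le Ce^{-\eps n}.
\]
Almost every $z$ lies in only finitely many of these sets. By the ergodic theorem, the ratio of consecutive integers $n$ with $z\in\Theta^n\Gamma$ tends to one. The upper limit is therefore at most $(P(\chi)+2\eps)/\chi$, and we conclude by \eqref{var}.
\end{proof}

\section{Lower estimate of the dimension}\label{low}

In the lemmas of this section we assume (H1)--(H3) and $\lambda_1>0$. Fix a finite set $\mathcal X$ of admissible numbers. Let $\eps\in(0,1/2)$ be so small that Lemma \ref{norms} applies to each of them and $2\eps<\chi$ for all positive $\chi\in\mathcal X$. The splitting and the norms depend on $\chi$, but we can use one function $K$ for all of them.

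Put $\varrho(z)=\varsigma K(z)^{-2}$, where $\varsigma\in(0,1)$ will be fixed in the next lemma. We say that $y$ \emph{shadows $z$ up to time $n$} if $\|y_j-x_j\|\le\varrho(\Theta^jz)$ for $0\le j\le n$. For $q\in\{1,2\}$ we give $V^q$ the product splitting $v=v^u+v^s$ and the product Hilbert norms. The \emph{cone} at $z$ is the set $\{|v^s|_z\le|v^u|_z\}$.

\begin{lemma}\label{cone}
If $\varsigma$ is small, the following holds for $\chi\in\mathcal X$, $k=k(\chi)$ and $q\in\{1,2\}$.
\begin{enumerate}
\item[(i)] Let $T$ be an average of operators $\bigoplus_{i\le q}D_x\Phi(y^i,\omega_0)$ with $\|y^i-x\|\le\varrho(z)$. Then $T$ has norm at most $e^{\lambda_1+1}$ from $|\cdot|_z$ to $|\cdot|_{\Theta z}$. It maps the cone into the cone, and $|(Tv)^u|\ge e^{-\chi}|v^u|$ on the cone. On every $qk$-dimensional subspace of the cone, the determinant of $v^u\mapsto(Tv)^u$ has modulus at least $e^{q(\lambda_1+\dots+\lambda_k-2k\eps)}$.
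\item[(ii)] If $y$ shadows $z$ up to time $n$, then for $0\le j\le n$
\[
\|y_j-x_j\|\le2e^{-\chi j}\max\big(|y-x|_z,\ e^{\chi n}|y_n-x_n|_{\Theta^nz}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the Lyapunov norms, $T$ differs from $\bigoplus_{i\le q}J(z)$ by at most $K(\Theta z)M(z)\varrho(z)\le2\varsigma$. For small $\varsigma$, Lemma \ref{norms} gives the bound on the norm, the lower bound on the cone, and
\begin{equation}\label{stab}
|(Tv)^s|\le e^{-\chi}\max(|v^u|,|v^s|)\qquad\text{for all }v.
\end{equation}
So the cone is preserved. A $qk$-dimensional subspace of the cone is a graph over $(E^u)^q$. On it, the map $v^u\mapsto(Tv)^u$ is within $3\varsigma$ of $\bigoplus J|_{E^u}$, whose inverse has norm at most $e^\chi$. This gives the bound on the determinant.

For (ii) put $v_j=e^{\chi j}(y_j-x_j)$ and $m_j=\max(|v_j^u|,|v_j^s|)$. Then $v_{j+1}=e^\chi T_jv_j$ with $T_j$ as in (i). By \eqref{stab}, $m_j$ does not increase as long as $v_j$ is outside the cone. Once $v_j$ is in the cone it stays there, and $m_j$ does not decrease. Hence $m_j\le\max(m_0,m_n)$.
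\end{proof}

By Lusin's theorem we can choose a compact set $\Gamma$ with $\mu(\Gamma)>1-\eps$, contained in an invariant set on which all the above objects are defined, such that:
\begin{itemize}
\item Lemma \ref{cover} holds for $\chi=1$ and for all positive $\chi\in\mathcal X$;
\item on $\Gamma$ we have $K\le K_0$ and $\omega_{-1}\in W_*$, and each $E^u(z)$ has a $\|\cdot\|$-orthonormal basis depending continuously on $z$;
\item one compact set $\mathcal K\subset V$ contains $x$ and $\operatorname{supp}\mu_\omega$ for all $(x,\omega)\in\Gamma$.
\end{itemize}
For the last property we make $\operatorname{supp}\mu_\omega$ continuous on $\Gamma$ in the Hausdorff metric. With $\delta_0=\varsigma K_0^{-2}$ we have
\begin{equation}\label{rad}
\varrho(\Theta^jz)\ge\delta_0e^{-2\eps j}\qquad\text{for }z\in\Gamma,\ j\ge0.
\end{equation}
We call a compact subset of $V^q\times W_*$ \emph{regular} if $q=1$, or if $q=2$ and its points $(x,y,w)$ satisfy $x\ne y$. The map $\Phi$ acts componentwise on $\by\in V^q$.

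\begin{lemma}[Volume]\label{vol}
Let $\chi\in\mathcal X$, $k=k(\chi)$, and let $\mathcal C\subset V^q\times W_*$ be regular. Then $\mathcal C\times\Gamma$ is covered by finitely many open sets $O_1\times O_2\times O_3\subset V^q\times W\times\Gamma$, each equipped with an injective linear map $h:\R^{qk}\to\mathcal D$, with the following property.

Given $\by\in O_1$, $w\in W$, $\bar z=(\bar x,\bar\omega)\in O_3$ and $n\ge1$, let $\mathcal G$ be the set of $g\in\R^{qk}$ such that $w+hg\in O_2$ and every component $y$ of $\Phi(\by,w+hg)$ shadows $\bar z$ up to time $n$ and satisfies $\|y_n-\bar x_n\|\le e^{-\chi n}$. Then
\[
\operatorname{Leb}(\mathcal G)\le Ce^{-qn(P(\chi)-3k\eps)},
\]
where $C$ does not depend on $\by$, $w$, $\bar z$ or $n$.
\end{lemma}

\begin{proof}
The chosen bases define $\|\cdot\|$-isometries $I_{\bar z}:\R^{qk}\to E^u(\bar z)^q$ that are continuous on $\Gamma$. By (H3) and the density of $\mathcal D$, for each $(\by,w',\bar z)\in\mathcal C\times\Gamma$ there is $h$ with
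\[
\|D_w\Phi(\by,w')h-I_{\bar z}\|<\frac1{4K_0}.
\]
In particular $h$ is injective. The inequality persists on a product neighborhood whose factor $O_2$ is convex, and we take a finite subcover.

Any operator $L$ within $1/(4K_0)$ of $I_{\bar z}$ satisfies $|(Lg)^u|_{\bar z}\ge\frac34|g|$ and $|(Lg)^s|_{\bar z}\le\frac14|g|$. This applies to the derivatives of $g\mapsto\Phi(\by,w+hg)$ on $\{w+hg\in O_2\}$, and to their averages along segments. Let $\by_n(g)$ be the image of $\Phi(\by,w+hg)$ after $n$ steps with the noise $\bar\omega$, and set
\[
\Psi(g)=\big(\by_n(g)-(\bar x_n,\dots,\bar x_n)\big)^u\in E^u(\Theta^n\bar z)^q.
\]
For distinct $g,g'\in\mathcal G$, the difference of the two trajectories starts as a nonzero vector of the cone. It evolves by operators as in Lemma \ref{cone}(i), because both trajectories shadow $\bar z$. Thus the $C^1$ map $\Psi$ is injective on $\mathcal G$. By the same lemma, its Jacobian on $\mathcal G$ with respect to $|\cdot|_{\Theta^n\bar z}$ is at least $ce^{qn(\lambda_1+\dots+\lambda_k-2k\eps)}$. In that norm $\Psi(\mathcal G)$ lies in a ball of radius $2K_0e^{(\eps-\chi)n}$. Since $P(\chi)=\lambda_1+\dots+\lambda_k+k\chi$, the area formula gives the result.
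\end{proof}

Combining Lemmas \ref{cover} and \ref{vol} we obtain the central estimate.

\begin{lemma}[Transversality]\label{trans}
Let $\chi\in\mathcal X$ be positive and let $\mathcal C\subset V^2\times W_*$ be regular. Then for all $n\ge1$
\[
\hat\mu\Big\{(x_{-1},y_{-1},\omega_{-1})\in\mathcal C,\ (x,\omega)\in\Gamma,\ \|x_j-y_j\|\le\tfrac12\delta_0e^{-\chi j}\text{ for }0\le j\le n\Big\}\le Ce^{-n(P(\chi)-7k(\chi)\eps)}.
\]
\end{lemma}

\begin{proof}
We may intersect the event with the condition that $((x_{-1},y_{-1}),\omega_{-1},z)$ lies in one of the sets of Lemma \ref{vol}. Apply Lemma \ref{split} to the corresponding map $h$ and condition on $(x_{-1},y_{-1},\omega^\perp)$. The vector $g$ keeps its bounded density, so it is enough to estimate the Lebesgue measure of the set of $g$ for which the event occurs.

For these $g$, the points $z(g)=(x(g),\omega(g))$ lie in $\Gamma[\omega^\perp]$. By Lemma \ref{cover}, the $x(g)$ are covered by $Ce^{n(P(\chi)+\eps)}$ $(\chi,\delta_0/2,n)$-tubes. In each tube that is met, choose one such point $\bar z=z(\bar g)$. If $x(g)$ lies in this tube, then both $x_j(g)$ and $y_j(g)$ are within $\delta_0e^{-\chi j}$ of $\bar x_j$ for $j\le n$. By \eqref{rad} both trajectories shadow $\bar z$. Lemma \ref{vol} with $q=2$ bounds the measure of these $g$ by $Ce^{-2n(P(\chi)-3k(\chi)\eps)}$. We sum over the tubes and use $k(\chi)\ge1$.
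\end{proof}

The constant in Lemma \ref{trans} depends on $\mathcal C$ in an unknown way. We must therefore prevent two trajectories from separating during long excursions outside $\Gamma$. Call $j$ a \emph{visit} of $z$ if $\Theta^jz\in\Gamma$. Its \emph{length} is $\tau(\Theta^jz)$, where $\tau$ is the first return time to $\Gamma$. For $\delta\le\delta_0$, the visit is \emph{$\delta$-tight} for $y$ if
\[
\|x_{j+i}-y_{j+i}\|\le\delta e^{-i}\qquad\text{for }0\le i\le\tau(\Theta^jz).
\]
In that case, by \eqref{rad}, $y_j$ shadows $\Theta^jz$ until the next visit.

\begin{lemma}\label{class}
Let $\delta\in(0,\delta_0]$ and $\eta>0$. There are $T$ and Borel sets $Z_n$ such that almost every $z$ satisfies $z\in Z_n$ and $\Theta^{-n}z\in Z_n$ for all large $n$, and such that the following holds. Each set $Z_n[\omega]$ splits into at most $e^{\eta n}$ Borel classes, and for two points of one class, every visit $j\in[0,n]$ of the first with length greater than $T$ is $\delta$-tight for the second.
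\end{lemma}

\begin{proof}
Let $b=P(1)+2$ and $\eta'=\eta/(2b)$. Put $f=\tau\mathbf 1_{\Gamma\cap\{\tau>T\}}$. By Kac's lemma, $\int f\,d\mu<\eta'$ for large $T$. The sets $Z_n=\{\sum_{j=0}^nf\circ\Theta^j\le\eta'n\}$ then have the first property by the ergodic theorem.

For each $j$ and $t$, cover the projection of $\Gamma[\theta_j\omega]$ by $C_\delta e^{(b-1)t}$ $(1,\delta,t)$-tubes. Label each visit $j\in[0,n]$ of length $t>T$ by $t$ and by the first of these tubes that contains $x_j$. Leave the other times unlabeled. Points with the same labels form a class, and the tightness follows. On $Z_n$ the recorded lengths add up to at most $\eta'n$. Giving weight $e^{-bt}$ to a label of length $t$, we see that the number of classes is at most
\[
e^{b\eta'n}\Big(1+C_\delta\sum_{t>T}e^{-t}\Big)^{n+1},
\]
which is at most $e^{\eta n}$ if $T$ is large.
\end{proof}

Pairs that do not separate at all will be controlled by entropy. For a finite Borel partition $\alpha$ of $V$, let $\alpha(x)$ be the atom containing $x$. Writing $\mathsf H$ for conditional Shannon entropy under $\mu$, put
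\[
\mathsf h(\alpha)=\mathsf H\big(\alpha(x_0)\,\big|\,(\alpha(x_j))_{j<0},\ \omega\big).
\]
The relative Shannon--McMillan--Breiman theorem \cite{B}, applied to $\Theta^{-1}$, states that almost everywhere
\begin{equation}\label{SMB}
-\tfrac1n\log\mu_\omega\{y:\alpha(y_j)=\alpha(x_j)\text{ for }-n\le j\le0\}\longrightarrow\mathsf h(\alpha).
\end{equation}
For independent random diffeomorphisms the next statement follows from the entropy formula of \cite{LYent}.

\begin{lemma}\label{ent}
There is a finite Borel partition $\alpha$ of $V$ with $\mathsf h(\alpha)>0$.
\end{lemma}

\begin{proof}
Take $\mathcal X=\{\chi\}$ with an admissible $\chi\in(-\lambda_1,0)$. Put $\eta=P(\chi)/4>0$ and choose $\eps$ with $3k(\chi)\eps\le\eta$. Let $\Gamma$ be as above, and let $T$ and $Z_n$ be given by Lemma \ref{class} with $\delta=\delta_0$. By compactness there is $\delta'>0$ such that a visit $j$ of length at most $T$ is $\delta_0$-tight whenever $\|x_j-y_j\|\le\delta'$. Let $\alpha$ consist of $V\setminus\mathcal K$ and finitely many subsets of $\mathcal K$ of diameter at most $\delta'$.

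Suppose that $\mathsf h(\alpha)=0$, and let $a_n=(\alpha(x_0),\dots,\alpha(x_n))$. By the chain rule and invariance,
\[
\mathsf H\big(a_n\,\big|\,(\omega_i)_{i\ge0}\big)=\sum_{j=0}^n\mathsf H\big(\alpha(x_0)\,\big|\,(\alpha(x_i))_{-j\le i<0},\ (\omega_i)_{i\ge-j}\big).
\]
The terms decrease to $\mathsf h(\alpha)$, so the sum is $o(n)$. Let $\mathcal L_n$ be the list of those values of $a_n$ whose conditional probability given $(\omega_i)_{i\ge0}$ is at least $e^{-\eta n}$. It has at most $e^{\eta n}$ elements, and $\mu(a_n\in\mathcal L_n)\to1$ by Markov's inequality. Hence, for a suitable compact set $\mathcal C\subset V\times W_*$, the events
\[
\{(x_{-1},\omega_{-1})\in\mathcal C,\ z\in\Gamma\cap Z_n,\ a_n\in\mathcal L_n\}
\]
have probability at least $1/4$ for large $n$.

We estimate this probability as in Lemma \ref{trans}, now with $q=1$. Conditioning on $(x_{-1},\omega^\perp)$ fixes $\mathcal L_n$. The points $z(g)$ of the event fall into at most $e^{2\eta n}$ groups according to their class and the value of $a_n$. Choose a point $\bar z$ in a group. All its visits in $[0,n]$ are $\delta_0$-tight for the other members: the long ones by Lemma \ref{class}, and the others by the choice of $\alpha$. As $0$ is a visit, all members shadow $\bar z$ up to time $n$, and $\|x_n-\bar x_n\|\le1\le e^{-\chi n}$. By Lemma \ref{vol} the probability is at most $Ce^{2\eta n}e^{-3\eta n}$, which is a contradiction.
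\end{proof}

We are now in a position to prove the main result.

\begin{theorem}\label{main}
Let $H\in(0,1)$ and let $\mu$ be an ergodic Markov measure such that (H1)--(H3) hold. If $\lambda_1\ne0$, then
\[
\lim_{r\to0}\frac{\log\mu_\omega(B(x,r))}{\log r}=d_L\qquad\text{for $\mu$-almost every }(x,\omega).
\]
\end{theorem}

\begin{proof}
If $\lambda_1<0$, then $d_L=0$ and Theorem \ref{upper} suffices. Let $\lambda_1>0$ and fix $0<d<d'<d_L$. We have to show that the lower limit is at least $d$.

\emph{Step 1: constants.} Take $\alpha$ from Lemma \ref{ent}, and put $\sigma=\mathsf h(\alpha)/(3d_L)$ and $r_n=e^{-\sigma n}$. Choose $\kappa\in(0,1)$ so small that $\sigma'=\sigma-(\lambda_1+2)\kappa$ satisfies $(1-\kappa)\sigma'd_L>\sigma d'$. Let $\mathcal X$ be a finite set of positive admissible numbers that meets $[(1-\kappa)s,s]$ for every $s\in[\sigma'/2,2\sigma'/\kappa]$. Let $\bar k=\max_{\mathcal X}k(\chi)$. Take $\eps$ as at the beginning of this section, with moreover
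\begin{equation}\label{choice}
2\eps\le\sigma',\qquad(1-\kappa)\sigma'd_L-14\bar k\eps\ge\sigma d',
\end{equation}
and let $\Gamma$, $K_0$, $\mathcal K$, $\delta_0$ be the associated objects.

Put $\eta=(d'-d)\sigma/4$. Choose $\eta'>0$ so small that, for large $n$, there are at most $e^{\eta n}$ ways to select at most $\eta'n$ times in $[-n,0]$ and assign an atom of $\alpha$ to each. Choose compact subsets of the atoms whose union $Q$ satisfies $\mu(x\notin Q)<\eta'$. Let $\delta\le\delta_0/(4K_0)$ be smaller than the distances between these subsets. Finally, take $T$ and $Z_n$ from Lemma \ref{class}.

Let $\Gamma_n$ be the set of $z\in\Gamma$ such that
\begin{enumerate}
\item[(a)] $\Theta^{-n}z\in Z_n$, and $x_j\notin Q$ for at most $\eta'n$ times $j\in[-n,0]$;
\item[(b)] $z$ has a visit in $[-n,-n/2]$;
\item[(c)] $\mu_\omega\{y:\alpha(y_j)=\alpha(x_j)\text{ for }-n/2\le j\le0\}\le r_n^{d_L}$.
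\end{enumerate}
By the ergodic theorem and \eqref{SMB}, almost every $z\in\Gamma$ lies in $\Gamma_n$ for all large $n$.

\emph{Step 2: close pairs.} Let $\mathcal E_n$ be the set of $(x,y,\omega)$ with the following properties: $z\in\Gamma_n$; $\|x-y\|\le4r_n$; every visit of $z$ in $[-n,0]$ of length greater than $T$ is $\delta$-tight for $y$; and $\alpha(x_j)=\alpha(y_j)$ whenever $j\in[-n,0]$ and $\|x_j-y_j\|\le\delta$. We claim that for large $n$
\begin{equation}\label{pairs}
\hat\mu(\mathcal E_n)\le Cn\,r_n^{d'}.
\end{equation}
If all visits in $[-n,0)$ are $\delta$-tight, then $\|x_j-y_j\|\le\delta$ on $[-n/2,0]$ by (b). By (c), this part of $\mathcal E_n$ has measure at most $r_n^{d_L}$.

Otherwise consider the last visit in $[-n,0)$ that is not tight. Its length is at most $T$. Let $j\le0$ be the following visit. For $1\le t\le T$ the set
\[
\Big\{(z,y)\in\Gamma\times\mathcal K:\ \Theta^tz\in\Gamma,\ \max_{0\le s\le t}\|x_s-y_s\|\ge\delta e^{-T}\Big\}
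\]
is compact, and $x\ne y$ on it. Let $\mathcal C$ be the union over $t$ of the images of these sets under $(z,y)\mapsto(x_{t-1},y_{t-1},\omega_{t-1})$. It does not depend on $n$, and it is regular by the injectivity in (H1). Since $y_i\in\operatorname{supp}\mu_{\theta_i\omega}$ for all $i$ almost surely, we have $(x_{j-1},y_{j-1},\omega_{j-1})\in\mathcal C$.

By the choice of $j$, we have $\|x_j-y_j\|\le\delta$ for large $n$, and the trajectory of $y$ shadows that of $z$ from time $j$ to time $0$. The shadowing continues up to time $m=\lfloor\kappa n\rfloor$. Indeed, Lemma \ref{cone}(i) and \eqref{rad} give inductively, for $0\le s\le m$ and each of our norms,
\[
|x_s-y_s|_{\Theta^sz}\le4K_0r_ne^{(\lambda_1+1)s}\le\delta e^{-\sigma'n}\le\varrho(\Theta^sz).
\]
The number $N=m-j$ lies in $[\kappa n/2,2n]$, so there is $\chi\in\mathcal X$ with $(1-\kappa)\sigma'n\le\chi N\le\sigma'n$. Lemma \ref{cone}(ii) yields
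\[
\|x_{j+s}-y_{j+s}\|\le2K_0\delta e^{-\chi s}\le\tfrac12\delta_0e^{-\chi s},\qquad0\le s\le N.
\]
We apply Lemma \ref{trans} at time $j$, using the invariance of $\hat\mu$. By \eqref{var} and \eqref{choice}, each value of $j$ contributes at most
\[
Ce^{-N(P(\chi)-7\bar k\eps)}\le Ce^{-d_L\chi N+14\bar k\eps n}\le Cr_n^{d'}.
\]
This proves \eqref{pairs}.

\emph{Step 3: conclusion.} Let $Y_n=\{z\in\Gamma_n:\mu_\omega(B(x,r_n))>r_n^d\}$, with fibers $Y_n(\omega)$. A subset of $Y_n(\omega)$ whose points are more than $2r_n$ apart has at most $r_n^{-d}$ elements. So $Y_n(\omega)$ splits into at most $r_n^{-d}$ Borel sets of diameter at most $4r_n$. Refine this partition by the class of $\Theta^{-n}z$, and by the list of times $j\in[-n,0]$ with $x_j\notin Q$ together with their atoms $\alpha(x_j)$. We obtain at most $r_n^{-d}e^{2\eta n}$ sets, and $(x,y,\omega)\in\mathcal E_n$ whenever $x$ and $y$ lie in the same set. By the Cauchy--Schwarz inequality and \eqref{pairs},
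\[
\mu(Y_n)^2\le\int\mu_\omega(Y_n(\omega))^2\,\PP(d\omega)\le r_n^{-d}e^{2\eta n}\hat\mu(\mathcal E_n)\le Cne^{-2\eta n}.
\]
By the Borel--Cantelli lemma, almost every $z\in\Gamma$ satisfies $\mu_\omega(B(x,r_n))\le r_n^d$ for large $n$. Since $r_{n+1}/r_n$ is constant, the lower limit is at least $d$ at these points. As $\mu(\Gamma)>1-\eps$ and $\eps$ can be arbitrarily small, the theorem follows.
\end{proof}

\section{The dimension formula for (\ref{P})}\label{secP}

We begin with a criterion for (H2) that will serve in both applications.

\begin{lemma}\label{attr}
Assume (H1) and that each $\Phi(\cdot,w)$ maps bounded sets to relatively compact sets. Assume also that for some $a\in(0,1)$ and $c,p>0$
\begin{equation}\label{diss}
\|\Phi(x,w)\|\le a\|x\|+c(1+\|w\|)^p,\qquad\log M(x,\omega)\le c(1+\|x\|+\|\omega_0\|)^p.
\end{equation}
Then there are a compact random attractor $\mathcal A(\omega)$ and at least one ergodic Markov measure. Every Markov measure is carried by $\mathcal A$ and satisfies (H2).
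\end{lemma}

\begin{proof}
The radius $R(\omega)=1+c\sum_{j\ge1}a^{j-1}(1+\|\omega_{-j}\|)^p$ has moments of all orders. The closure $\mathcal B(\omega)$ of $\Phi(B(0,R(\theta_{-1}\omega)),\omega_{-1})$ is compact, forward invariant, pullback absorbing and determined by the past. Hence $\mathcal A=\bigcap_n\Theta^n\mathcal B$ is a random attractor, and the Markov measures on it form a nonempty compact convex set; see \cite{CrF94} and \cite[Chapter 1]{A}. Under any Markov measure $a^n\|x_{-n}\|\to0$ in probability, so $\|x\|\le R(\omega)$ almost surely. By invariance $x\in\mathcal A(\omega)$, and (H2) follows.

It remains to see that an extreme Markov measure $\mu$ is ergodic. Let $I$ be an invariant set. By injectivity, the $\sigma$-algebras $\mathcal F_n=\sigma(x_n,(\omega_j)_{j<n})$ increase to the full $\sigma$-algebra. The $L^2$ distance between $\mathbf 1_I$ and its conditional expectation on $\mathcal F_n$ does not depend on $n$, so $I\in\mathcal F_0$ up to a null set. If $0<\mu(I)<1$, the normalized restrictions of $\mu$ to $I$ and to its complement have marginal $\PP$, by the ergodicity of $\theta_1$. They are thus Markov measures, and $\mu$ is not extreme.
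\end{proof}

For the rest of this section let $H>1/2$. Let $-A$ be strictly positive and self-adjoint with compact inverse. We denote its eigenvalues by $a_1\le a_2\le\cdots$ and its eigenvectors by $e_i$, and put $S(t)=e^{tA}$ and $V_\delta=D((-A)^\delta)$. We assume that $F:V\to V$ and $G:V\to L_2(U,V)$ are of class $C^4$ and bounded together with their derivatives. Writing $\bar w(t)=(t,w(t))$ and $\bar G=(F,G)$, equation \eqref{P} reads
\begin{equation}\label{mild}
u(t)=S(t)x+\int_0^tS(t-r)\bar G(u(r))\,d\bar w(r).
\end{equation}
Fix $\beta\in(1/2,\gamma)$. As in \cite{CGGS} and \cite{GSV} we use the weighted H\"older norms
\[
\|u\|_{\beta;s,t}=\sup_{[s,t]}\|u\|+\sup_{s<r<r'\le t}(r-s)^\beta\frac{\|u(r')-u(r)\|}{(r'-r)^\beta},\qquad\|u\|_\beta=\|u\|_{\beta;0,1},
\]
and the corresponding space $C^\beta_\beta$ of continuous paths on $[0,1]$. By \cite[Theorem 8]{GSV}, equation \eqref{mild} has a solution in $C^\beta_\beta$. The proof of \cite[Lemma 5]{GSV} gives, for $0\le\delta<\gamma$,
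\begin{equation}\label{conv}
\Big\|\int_s^tS(t-r)g(r)\,d\bar w\Big\|_{V_\delta}\le c(t-s)^{\gamma-\delta}\|\bar w\|\,\|g\|_{\beta;s,t}.
\end{equation}
For $I(r)=\int_s^rS(r-\cdot)g\,d\bar w$, the increment $I(r')-I(r)$ is the sum of an integral over $[r,r']$ and of $(S(r'-r)-\mathrm{id})I(r)$. Using \eqref{conv} with $\delta=0$ and $\delta=\beta'$ we obtain
\begin{equation}\label{conv2}
\|I\|_{\beta';s,t}\le c(t-s)^\gamma\|\bar w\|\,\|g\|_{\beta;s,t},\qquad\beta\le\beta'<\gamma.
\end{equation}
Derivatives and differences of solutions satisfy linear equations
\begin{equation}\label{lin}
v(t)=S(t)v_0+\int_0^tS(t-r)\big(C(r)v(r)+g(r)\big)\,d\bar w(r),
\end{equation}
with $\|C\|_\beta$ and $\|g\|_\beta$ finite. Let $n=1+\lceil(c\|\bar w\|\|C\|_\beta)^{1/\gamma}\rceil$ with $c$ large. By \eqref{conv2}, the integral operator acting on $v$ has norm at most $1/2$ on intervals of length $2/n$. Solving successively on the overlapping intervals $[j/n,(j+2)/n]$, we find that \eqref{lin} has a unique solution, and
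\begin{equation}\label{linb}
\|v\|_\beta\le e^{cn}\big(\|v_0\|+\|\bar w\|\|g\|_\beta\big).
\end{equation}
In particular the solution of \eqref{mild} is unique, and we set $\Phi(x,w)=u(1)$. To prove injectivity we adapt the Carleman method of Lions and Malgrange \cite{LM}, working in fractional Sobolev spaces in time.

\begin{lemma}[Backward uniqueness]\label{back}
If $v$ solves \eqref{lin} with $g=0$ and $v(1)=0$, then $v=0$.
\end{lemma}

\begin{proof}
For $\tau\ge1$ put $\|f\|_{s,\tau}=\|(\tau-\partial_t^2)^{s/2}f\|_{L^2(\R)}$. For $a\in\R$ let $L=\partial_t+a-\tau t$. The harmonic oscillator $N=L^*L=-\partial_t^2+(a-\tau t)^2+\tau$ satisfies $N\ge\tau-\partial_t^2$ and $NL=L(N+2\tau)$. Therefore, for $f\in C_c^\infty(\R)$,
\[
\|N^{-1/4}Lf\|^2=\big(N(N+2\tau)^{-1/2}f,f\big)\ge3^{-1/2}\|N^{1/4}f\|^2.
\]
By the operator monotonicity of the square root,
\begin{equation}\label{carl}
\|f\|_{1/2,\tau}\le2\|Lf\|_{-1/2,\tau}.
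\end{equation}
This extends to compactly supported $f\in H^{1/2}(\R)$, and the constant does not depend on $a$ or $\tau$.

Fix $t_0\in(0,1)$. The Young integral $Y(t)=\int_{t_0/2}^tC\,d\bar w$ is a $\gamma$-H\"older path in $L(V)$, which we extend by constants outside $[t_0/2,1]$. By mollification, $Y=\sum_{j\ge0}Y_j$ with $\|Y_j\|_\infty\le c2^{-j\gamma}$ and $\|\dot Y_j\|_\infty\le c2^{j(1-\gamma)}$. Multiplication by $\dot Y_j$ has norm at most $c2^{j(1-\gamma)}$ on $L^2(\R,V)$. After an integration by parts, it has norm at most $c2^{-j\gamma}$ from $H^1$ to $H^{-1}$. Fix $s\in(1-\gamma,1/2)$. Interpolating and summing over $j$, we see that multiplication by $\dot Y$ is bounded from $H^s(\R,V)$ to $H^{-s}(\R,V)$. On compactly supported $\beta$-H\"older paths it agrees with the product defined by the Young integral.

Extend $v$ by zero for $t>1$. Let $\phi$ be smooth, equal to $0$ for $t\le t_0/2$ and to $1$ for $t\ge t_0$. The path $f=e^{\tau t^2/2}\phi v$ is compactly supported and $\beta$-H\"older, so it lies in $H^{1/2}(\R,V)$. In the sense of distributions,
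\[
(\partial_t+a_i-\tau t)(f,e_i)=\big(\dot Yf+e^{\tau t^2/2}\dot\phi v,e_i\big).
\]
Applying \eqref{carl} and summing the squares over $i$, we get
\[
\|f\|_{1/2,\tau}\le c\|f\|_{H^s}+ce^{\tau t_0^2/2}\le c\tau^{s/2-1/4}\|f\|_{1/2,\tau}+ce^{\tau t_0^2/2},
\]
with $c$ independent of $\tau$. Hence $\|f\|_{L^2}\le2ce^{\tau t_0^2/2}$ for large $\tau$. Letting $\tau\to\infty$ shows that $v=0$ on $(t_0,1]$, and $t_0$ was arbitrary.
\end{proof}

\begin{theorem}\label{thP}
Let $H>1/2$ and let $A$, $F$, $G$ be as above. Assume that
\begin{equation}\label{two}
\{(G(x)e,G(y)e):e\in U\}\quad\text{is dense in $V\times V$ whenever }x\neq y.
\end{equation}
Then \eqref{P} has a random attractor $\mathcal A$ and at least one ergodic Markov measure. Every ergodic Markov measure with $\lambda_1\ne0$ satisfies \eqref{exact}, and in that case $\mathcal A(\omega)$ has Hausdorff dimension at least $d_L$ almost surely.
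\end{theorem}

\begin{proof}
Fix $\beta'\in(\beta,\gamma)$, and put $\vartheta=\beta/\beta'$ and $p=1/(1-\vartheta)$. Being bounded and Lipschitz, $\bar G$ is $\vartheta$-H\"older, so $\|\bar G(u)\|_\beta\le c(1+\|u\|_{\beta'}^\vartheta)$. By \eqref{conv2}, the norm $\|u\|_{\beta'}$ is finite and at most $c\|x\|+c\|\bar w\|(1+\|u\|_{\beta'}^\vartheta)$. Young's inequality and \eqref{conv} give, for every $\eta>0$,
\[
\|u\|_{\beta'}\le c\|x\|+c(1+\|w\|)^p,\qquad\|u(1)-S(1)x\|_{V_{1/2}}\le\eta\|x\|+c_\eta(1+\|w\|)^p.
\]
Since $\|S(1)\|<1$ and $V_{1/2}$ is compactly embedded in $V$, we obtain the first bound in \eqref{diss} and the compactness of $\Phi(\cdot,w)$.

The map $u\mapsto\bar G(u)$ is of class $C^2$ between the spaces $C^\beta_\beta$, and the integral is bounded and bilinear. By \eqref{linb} the implicit function theorem applies to \eqref{mild}, so $\Phi\in C^2$. The first and second derivatives with respect to $x$ solve \eqref{lin} with $C=D\bar G(u)$, and with $g=0$ and $g=D^2\bar G(u)(v,v')$ respectively, where $v$, $v'$ are first derivatives. Thus \eqref{linb} gives the second bound in \eqref{diss}, with a larger $p$. By \eqref{conv}, $D_x\Phi$ is bounded into $V_{1/2}$ and hence compact. Lemma \ref{back} shows that $D_x\Phi$ is injective. Applied to the difference of two solutions $u$, $u'$, with $C=\int_0^1D\bar G(su+(1-s)u')ds$, it shows that $\Phi(\cdot,w)$ is injective. So (H1) holds and Lemma \ref{attr} applies.

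We check (H3) with $W_*=W$. For $e\in U$ let $h_\tau(t)=\tau^{-1}(t-1+\tau)^+e$. The derivative $v$ of $u$ in the direction $h_\tau$ vanishes on $[0,1-\tau]$. On $[1-\tau,1]$ it satisfies
\[
v(t)=\frac1\tau\int_{1-\tau}^tS(t-r)G(u(r))e\,dr+\int_{1-\tau}^tS(t-r)D\bar G(u(r))v(r)\,d\bar w.
\]
By \eqref{conv2}, the first term is bounded in $\|\cdot\|_{\beta;1-\tau,1}$ as $\tau\to0$, and the operator in the second has norm $O(\tau^\gamma)$. Hence $D_w\Phi(x,w)h_\tau\to G(\Phi(x,w))e$, and the same holds for $y$. If $x\ne y$ then $\Phi(x,w)\ne\Phi(y,w)$, so (H3) follows from \eqref{two}. Theorem \ref{main} gives \eqref{exact}, and the last assertion is the mass distribution principle.
\end{proof}

\begin{example}
Let $U$ have the basis $(f_{ij})_{i\ge0,j\ge1}$ and put $G(u)f_{ij}=b_{ij}g_i(u)e_j$. Here $g_0=1$, $g_i(u)=\arctan(u,e_i)$ for $i\ge1$, and the $b_{ij}\ne0$ are square summable. If $x\ne y$, then $g_i(x)\ne g_i(y)$ for some $i$, so the set in \eqref{two} contains all $(e_j,0)$ and $(0,e_j)$. Condition \eqref{two} is preserved when further independent noises are added. Thus any equation of the class considered here satisfies it after an arbitrarily small random perturbation.
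\end{example}

\section{The dimension formula for the Navier--Stokes equations}\label{secNS}

Let $V$ be the space of real mean-zero functions in $L^2(\mathbb T^2)$, where $\mathbb T^2=\R^2/2\pi\Z^2$, and let $\mathcal S$ be the space of its smooth elements. For $\nu>0$, $f\in\mathcal S$ and $H\in(0,1)$ we consider the vorticity equation
\begin{equation}\label{NS}
du=(\nu\Delta u-B(u,u)+f)dt+d\omega,\qquad B(a,v)=\nabla^\perp\Delta^{-1}a\cdot\nabla v.
\end{equation}
Put $B_av=B(a,v)+B(v,a)$. We extend this expression and the $L^2$ pairing $\langle\cdot,\cdot\rangle$ bilinearly to complex functions. For $k\in\Z^2_*=\Z^2\setminus\{0\}$ let now $e_k(\xi)=e^{ik\cdot\xi}$ and $B_k=B_{e_k}$. Then
\[
B_ke_l=c(k,l)e_{k+l},\qquad c(k,l)=(k\wedge l)\big(|k|^{-2}-|l|^{-2}\big),\qquad k\wedge l=k_1l_2-k_2l_1.
\]
The noise takes values in the span $U$ of the functions $\cos(k\cdot\xi)$ and $\sin(k\cdot\xi)$, where $k$ runs over a finite symmetric set $\mathcal Z\subset\Z^2_*$. We assume that $\mathcal Z$ is \emph{saturating}: the only subset of $\Z^2_*$ that contains $\mathcal Z$, and contains $k+l$ whenever it contains $k$ and $l$ with $c(k,l)\ne0$, is $\Z_*^2$ itself. An example is $\{\pm(1,0),\pm(1,1)\}$, see \cite{HM} and \cite{AS}.

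For $w\in W$, the function $u-w$ solves a deterministic equation of Navier--Stokes type whose coefficients are continuous in time and smooth in space. We use the following classical facts about it, see \cite{CF88} and \cite{KS}. The time-one map $\Phi$ is smooth on $V\times W$, and $\Phi(\cdot,w)$ and $D_x\Phi$ are compact and injective. The path $u-w$ is continuously differentiable on $(0,1]$ in every Sobolev space. The norms of $D_x\Phi$ and $D_x^2\Phi$ are at most $c\exp(c\int_0^1\|\nabla u\|^2dt)$. In particular (H1) holds.

To check \eqref{diss}, let $\zeta(t)=\int_0^te^{-b(t-s)}dw(s)$ with $b=b_0(1+\|w\|)^{1/\gamma}$. Then $\|\zeta(t)\|\le c\|w\|b^{-\gamma}\le cb_0^{-\gamma}$, and $v=u-\zeta$ satisfies
\[
\dot v=\nu\Delta v-B(u,v)-B(v+\zeta,\zeta)+(b+\nu\Delta)\zeta+f.
\]
We have $\langle B(u,v),v\rangle=0$, and $|\langle B(v,\zeta),v\rangle|\le c\|\zeta\|\|v\|^2$ because $U$ has finite dimension. For large $b_0$ this gives
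\[
\frac d{dt}\|v\|^2+\nu\|\nabla v\|^2\le c(1+\|w\|)^{2/\gamma},
\]
which implies both bounds in \eqref{diss}.

It remains to prove (H3). For a single trajectory the density of the range goes back to \cite{MP}, see also \cite{KNS}. We use the true roughness of the noise as in \cite{FS}. The use of the diagonal commutators $[B_j,B_{-j}]$ is borrowed from Bedrossian and Punshon-Smith \cite{BP}, who studied them for Galerkin truncations with computer algebra. Without truncation they can be handled by hand.

\begin{lemma}\label{NS2}
Equation \eqref{NS} satisfies (H3).
\end{lemma}

\begin{proof}
\emph{Step 1: the set $W_*$.} Let $\vartheta=\min(1,2\gamma)>H$. The square matrix with columns $s^{-H}(\omega(t+js)-\omega(t))$, $1\le j\le\dim U$, is almost surely invertible, and its law does not depend on $s$. So its least singular value, multiplied by $s^{H-\vartheta}$, tends to infinity almost surely along some sequence $s\downarrow0$. We obtain a Borel set $W_*$ of full measure on which
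\begin{equation}\label{rough}
\limsup_{s\downarrow0}s^{-\vartheta}|\langle a,w(t+s)-w(t)\rangle|=\infty\qquad\text{for all }a\in U\setminus\{0\},\ t\in\mathbb Q\cap(0,1).
\end{equation}

Fix $w\in W_*$ and $x\ne y$. Let $u$, $u'$ be the two solutions and write $\rho=u-u'=\sum_l\rho_le_l$. Since $\rho(1)\ne0$, there are $l_0$ and an interval $I=(t_1,1)$ on which $\rho_{l_0}$ does not vanish. Let $(\psi(1),\psi'(1))$ be orthogonal to the range in (H3). Solve backwards the adjoint equation $\dot\psi=-\nu\Delta\psi+B_u^*\psi$, and the same equation for $\psi'$ with $u'$ in place of $u$. Then $\int_0^1\langle\psi+\psi',\dot h\rangle dt=0$ for $h\in\mathcal D$, so
\begin{equation}\label{start}
\langle\psi(t)+\psi'(t),e_l\rangle=0\qquad\text{for }l\in\mathcal Z,\ t\in I.
\end{equation}
By continuity at $t=1$, it suffices to show that $\psi=\psi'=0$ on $I$.

\emph{Step 2: brackets.} Let $\Xi=(u,u',\psi,\psi')$. On $I$ the path $\Xi-(w,w,0,0)$ is $C^1$ in every Sobolev space, with derivative $X(\Xi)$, where $X$ is the quadratic vector field given by the four equations. Let $\mathcal I$ be the space of complex polynomials on $\mathcal S^4$, continuous for some Sobolev norm, that vanish at $\Xi(t)$ for all $t\in I$. Let $\partial_a$ be the derivative in the direction $(a,a,0,0)$.

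If $p\in\mathcal I$, Taylor's formula gives $\partial_{w(t+s)-w(t)}p(\Xi(t))=O(s^\vartheta)$. By \eqref{rough} and continuity, $\partial_ap\in\mathcal I$ for $a\in U$. Iterating, we see that $p$ vanishes at $\Xi(t)+(a,a,0,0)$ for all $a\in U$. Taking $a=w(t_0)-w(t)$ and differentiating at $t=t_0$, we get $Xp\in\mathcal I$. Thus $\mathcal I$ is preserved by $X$, by $\partial_a$ for $a\in U$, and by their commutators. Now
\[
Y_a:=[\partial_a,X]=(\nu\Delta a-B_au,\ \nu\Delta a-B_au',\ B_a^*\psi,\ B_a^*\psi'),\qquad[\partial_b,Y_a]=-\partial_{B_ab}.
\]
By saturation, $\partial_{e_k}$ and $Y_k=Y_{e_k}$ preserve $\mathcal I$ for every $k\in\Z^2_*$. Since $Y_k\langle\psi+\psi',e_l\rangle=c(k,l)\langle\psi+\psi',e_{k+l}\rangle$, it follows from \eqref{start} and saturation that $\psi'=-\psi$ on $I$.

Comparing the two adjoint equations we find $B_\rho^*\psi=0$. So, with $\bar u=(u+u')/2$,
\begin{equation}\label{mid}
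\dot\psi=-\nu\Delta\psi+B_{\bar u}^*\psi,\qquad\dot\rho=\nu\Delta\rho-B_{\bar u}\rho.
\end{equation}
Let $\mathcal T$ be the space of continuous operators $T$ on complex smooth mean-zero functions such that $\langle\psi,T\rho\rangle\in\mathcal I$. It contains every $B_k$, because $B_k\rho=B_\rho e_k$. It is stable under $T\mapsto[B_j,T]$, because $Y_j\langle\psi,T\rho\rangle=\langle\psi,[B_j,T]\rho\rangle$. Expanding $\bar u(t)$ in a Fourier series we deduce $\langle\psi,[B_{\bar u},T]\rho\rangle=0$ for $T\in\mathcal T$. Differentiating $\langle\psi,T\rho\rangle=0$ by means of \eqref{mid}, we see that $\mathcal T$ is also stable under $T\mapsto[\Delta,T]$.

\emph{Step 3: separation of the modes.} By the Jacobi identity, $\mathcal T$ is stable under commutation with $D_j=[B_j,B_{-j}]$. A direct computation gives $D_je_l=d_j(l)e_l$, where $d_j(\pm j)=0$ and otherwise
\[
d_j(l)=(j\wedge l)^2\big(|j|^{-2}-|l|^{-2}\big)\big(|l-j|^{-2}-|l+j|^{-2}\big).
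\]
For fixed $j$ this is bounded and odd in $l$. For fixed $l$ it is a rational function of $j\in\R^2$, smooth away from $0$ and $\pm l$. It is not differentiable at $l$, since at $j=l+\zeta$ it equals $-2|l|^{-4}(\zeta\wedge l)^2(\zeta\cdot l)|\zeta|^{-2}+O(|\zeta|^2)$. A rational function that vanishes at all but finitely many lattice points is zero. Therefore the functions $j\mapsto d_j(l)$ on $\Z^2_*$, with one $l$ taken from each pair $\pm l$, are linearly independent.

Fix $k$. On the set $\{l:k\wedge l\ne0\}$ consider the bounded functions
\[
m_j(l)=d_j(l+k)-d_j(l)=d_j(l+k)+d_j(-l),\qquad j\in\Z_*^2.
\]
By linear independence, $m_j(l)=m_j(l')$ for all $j$ if and only if $l'\in\{l,-l-k\}$. Let $T$ be $B_k$ or $[\Delta,B_k]$, and write $Te_l=b(l)e_{k+l}$ and $\psi^m=\langle\psi,e_m\rangle$. Commutation with $D_j$ multiplies $b(l)$ by $m_j(l)$. Hence at each time in $I$
\[
\sum_{l:\,k\wedge l\ne0}\phi(l)\,b(l)\rho_l\psi^{k+l}=0
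\]
for every polynomial $\phi$ in the $m_j$, and the series converges absolutely. Apply the Stone--Weierstrass theorem on a product of compact intervals containing the ranges of the $m_j$. It shows that the sum of $b(l)\rho_l\psi^{k+l}$ over each joint level set vanishes, that is,
\[
b(l)\rho_l\psi^{k+l}+b(-l-k)\rho_{-l-k}\psi^{-l}=0.
\]
Passing from $B_k$ to $[\Delta,B_k]$ multiplies the first term by $|l|^2-|l+k|^2$ and the second by the opposite number. If $|l|\ne|l+k|$, we conclude that $c(k,l)\rho_l\psi^{k+l}=0$.

Take $l=l_0$. We obtain $\psi^m\in\mathcal I$ for all $m$ outside a line and a finite set. Given any $m'\in\Z^2_*$, we can choose such an $m$ with $c(m'-m,m)\ne0$, since this excludes only two more lines. Then $Y_{m'-m}\psi^m=c(m'-m,m)\psi^{m'}$ belongs to $\mathcal I$. Hence $\psi=\psi'=0$ on $I$.
\end{proof}

Lemmas \ref{attr} and \ref{NS2}, together with Theorem \ref{main}, give our last result.

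\begin{theorem}\label{thNS}
Let $\nu>0$, $f\in\mathcal S$ and $H\in(0,1)$, and let the noise act with arbitrary positive intensities on a saturating set of modes. Then \eqref{NS} has a random attractor $\mathcal A$ and at least one ergodic Markov measure. Every ergodic Markov measure with $\lambda_1\neq0$ satisfies \eqref{exact}, and in that case $\mathcal A(\omega)$ has Hausdorff dimension at least $d_L$ almost surely.
\end{theorem}

For $H=1/2$, Markov measures correspond one-to-one to stationary distributions $\pi$ of the time-one Markov chain, and $\mu_\omega$ is the pullback limit of $\pi$ under the random dynamics \cite{A}. For $f=0$, Theorem \ref{thNS} therefore applies to the stationary distribution studied by Hairer and Mattingly \cite{HM}.

\end{document}
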